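\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\vol}{\operatorname{vol}}
\title{Polynomial-Time Community Detection in Balanced Signed Networks of Arbitrary Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Community detection in a balanced signed network begins with finding two meta-groups, with mostly positive edges within them and mostly negative edges between them. Efficient methods have required a block model, expansion, a lattice or planar structure, or growing degrees. We let the graph be arbitrary and the sign error rate be any constant below $1/2$. We prove that if any procedure can classify every pair of nodes from a small constant fraction of the edges, then a polynomial-time algorithm that uses all the edges computes the exact maximum likelihood estimator. The fraction depends only on the error rate. The estimator has an asymptotically optimal error exponent for each pair, and when the error rate is known, the posterior can also be sampled in polynomial time. Thus computational efficiency costs at most a constant factor in the amount of data needed to classify all pairs, on every graph.
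\end{abstract}

\section{Introduction}

In a \textit{signed network}, each edge records a friendly or a hostile relation. \textit{Structural balance theory} (Harary, 1953) predicts that the nodes split into two camps. Tang and Zhu (2025) gave a stochastic version, called population-level balance. Chen, Tang and Zhu (2026) asked how it can be used for community detection and proposed the balanced stochastic block model (BSBM), in which communities form two \textit{meta-groups}. They proved strong consistency of a profile-pseudo likelihood estimator for symmetric block models with at least logarithmic degrees and an informative initialization. Their algorithm is not guaranteed to find a global optimum.

Balance is a statement about signs. It says nothing about which nodes are connected, and real networks have hubs, clustering, geometry and bottlenecks. One would therefore like to know on which graphs balance alone permits efficient recovery. The likelihood is maximized by a partition that violates the fewest signs, but computing this number, the \textit{frustration index}, is NP-hard.

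For block models the picture is sharp (Heimlicher et al., 2012; Yun and Prouti\`ere, 2016). On other graphs, one line of work assumes special structure: a spectral gap and logarithmic degrees (Abbe et al., 2014), planarity (Globerson et al., 2015), or a lattice (Abbe et al., 2018). A second line allows any graph but needs polylogarithmic average degree, and its guarantees concern most of the edges (Makarychev et al., 2015; Guruswami et al., 2023). Lower bounds, in contrast, hold on all graphs: a pair of nodes cannot be classified unless bond percolation is likely to connect it (Abbe and Boix-Adser\`a, 2020; Polyanskiy and Wu, 2020).

We show that percolation is the only obstruction, up to a constant factor. Our contributions are as follows.
\begin{enumerate}
\item For every sign error rate below $1/2$, we compute the frustration index and an optimal partition in polynomial time, on every graph in which a small constant fraction of the edges is likely to connect each pair. Degrees may be bounded or highly heterogeneous, and no initialization is needed.
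\item We determine the minimax error exponent of each pair on these graphs, and we sample the posterior when the error rate is known.
\item We deduce that on every graph, a constant factor more data closes any gap between efficient and unrestricted classification of all pairs.
\end{enumerate}

The proof uses several earlier ideas. Lemma~\ref{l:bonds} adapts the converse Peierls argument of Easo, Severo and Tassion (2025). Lemma~\ref{l:linked} uses the smallest-first contraction from the recent solution of the Benjamini--Schramm question, as described and extended by Hartarsky, Severo and Teixeira (2026). Alternating merges with splits follows R\"acke (2002). Comparing Laplacians on expander pieces follows Guruswami et al.\ (2023). That comparison fails at bounded degree, and our main task is to repair it without accumulating errors over many merges.

Section~\ref{s:model} gives the model. Section~\ref{s:alg} presents the algorithm and its guarantee. Section~\ref{s:stat} establishes statistical optimality, and Section~\ref{s:end} concludes. All proofs are in the Appendix.

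\section{Balanced Signs on an Arbitrary Graph}\label{s:model}

Let $G=(V,E)$ be a graph, with parallel edges allowed, and let $N=|V|+|E|$. Node $i$ has an unknown meta-group $\nu_i\in\{\pm1\}$. The signs $A_e\in\{\pm1\}$ are independent, with
\begin{equation}\label{e:model}
\PP(A_e=1)=\frac{1+\eta_e\nu_i\nu_j}{2},\qquad e=\{i,j\}.
\end{equation}
The strengths $\eta_e\in[\eta,1]$ are unknown, and $\eta\in(0,1)$ is a known constant. Conditional on its memberships and its unsigned graph, a BSBM with sign strengths at least $\eta$ has this form. Here $G$ may come from any mechanism.

\textit{Percolation at rate $\lambda$} keeps each edge independently with probability $1-e^{-\lambda}$. We call a graph \textit{$a$-thick} if percolation at rate $1/a$ connects each pair of nodes with probability at least $1/2$. We say that an estimator \textit{classifies all pairs} if, for every $\nu$ and every pair $i,j$, it estimates $\nu_i\nu_j$ with error probability at most $1/4$. Thickness is necessary for this.

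\begin{proposition}\label{p:nec}
(a) If some estimator classifies all pairs from the signs of the edges kept by percolation at rate $1/a$, then $G$ is $a$-thick.
(b) If $\eta_e\equiv\eta$ and some estimator classifies all pairs from all the signs, then $G$ is $a_0$-thick, where $1-e^{-1/a_0}=\eta$.
\end{proposition}

For fixed $a$, thick graphs include expanders of large constant degree. More generally they include graphs satisfying an isoperimetric inequality of dimension above one with a large constant (Hartarsky et al., 2026). But thickness does not require boundaries to grow with volume. For example, take a chain of $L$ arbitrarily large cliques in which consecutive cliques are joined by $Ca\log L$ edges.

\section{Maximum Likelihood Estimation by Merging}\label{s:alg}

A labeling $\sigma\in\{\pm1\}^V$ \textit{violates} $e=\{i,j\}$ if $A_e\ne\sigma_i\sigma_j$. We minimize the number of violated edges, which is maximum likelihood when the strengths are equal. To break ties, a violated edge costs $1+\epsilon_e$. The numbers $\epsilon_e>0$ are chosen independently of the signs, have total less than one, and have distinct subset sums. A connected signed graph then has a unique minimizer up to a global sign, called its \textit{optimum}.

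The algorithm maintains a partition of an $a$-thick induced subgraph $H$ into \textit{blocks}, together with the exact optimum of each block. Exactness is what prevents errors from accumulating. The partitions never depend on the signs.

\paragraph{Linked blocks.}
An edge of $H$ between two blocks is \textit{crossing}. The crossing edges at a block $x$ are its \textit{ports}, and $d_x$ is their number. For $S\subseteq x$, the \textit{mass} $m(S)$ is the number of ports with an end in $S$, and $y(S)$ is the number of edges between $S$ and $x\setminus S$. Call $S$ \textit{minor} if $m(S)\le d_x/2$. Call it \textit{loose} if it is minor and
\[
y(S)<\min\{\sqrt{m(S)},\ell\},\qquad \ell=\lceil a\log N\rceil .
\]
A block is \textit{linked} if it is connected and has no loose subset. To \textit{refine} a partition is to split off components and loose sets until all blocks are linked.

\paragraph{The potential.}
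Progress is measured by $\Phi=\sum_x(d_x-6\sqrt{d_x})$. Splitting off a minor set changes $\Phi$ by at most $2y(S)-6(2-\sqrt2)\sqrt{m(S)}$, so refining never increases $\Phi$. To \textit{carve} a node set $S$ is to make it a block and replace each old block $x$ by $x\setminus S$. If $e(S)$ crossing edges lie inside $S$, carving changes $\Phi$ by at most
\begin{equation}\label{e:carve}
\sum_x\Big\{2y(S\cap x)+6\sqrt{m(S\cap x)}\Big\}-2e(S).
\end{equation}
We call $S$ \textit{profitable} if this is at most $-1$.

\paragraph{Aligning blocks.}
Let $\sigma^x$ be the optimum of block $x$. To align a family of blocks, we solve the semidefinite program
\begin{equation}\label{e:sdp}
\begin{aligned}
&\text{maximize}\quad \sum_{e=\{i,j\}:\ i\in x,\ j\in x'\ne x}A_e\,\sigma^x_i\sigma^{x'}_j\,\langle v_x,v_{x'}\rangle\\
&\text{subject to}\quad \|v_x\|=1,\qquad |\langle v_x,v_z\rangle\pm\langle v_{x'},v_z\rangle|\le1\pm\langle v_x,v_{x'}\rangle ,
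\end{aligned}
\end{equation}
and round with a random hyperplane to signs $\hat g_x$. For a fixed node $r_x\in x$, this gives the guess $\hat g_x\sigma^x_{r_x}$ of $\nu_{r_x}$.

Two further operations are defined in Lemma~\ref{l:track}. \textit{Transfer} obtains the optimum of a thick subgraph from that of a thick graph. \textit{Gluing} turns mostly correct guesses into an exact optimum. Proposition~\ref{p:merge} shows that one can always find a profitable set that is either \textit{small} or a union of blocks on which \eqref{e:sdp} works.

\begin{algorithm}[ht]
\caption{$\mathrm{Solve}(H,\mathcal P,M)$, where $\mathcal P$ has at most $M$ crossing edges}\label{alg}
\DontPrintSemicolon
Refine $\mathcal P$, and obtain the optimum of each block by transfer.\;
If $M\le\log N$, glue with every possible vector of guesses and return the best labeling of $H$.\;
\While{there are at least two blocks}{
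Find a profitable set $S$ by Proposition~\ref{p:merge}. Carve $S$ and refine.\;
Solve the new blocks outside $S$ by transfer.\;
\eIf{$S$ is small}{Solve each new block inside $S$ recursively, with the partition induced by the old blocks and with $\log^{52}M$ in place of $M$.}{Solve each new block inside $S$ by \eqref{e:sdp} and gluing, repeated on randomly perturbed signs as in Appendix~\ref{a:main}.}
}
Return the optimum of the remaining block.\;
\end{algorithm}

We run Algorithm~\ref{alg} on $G$, with singleton blocks and $M=N$, and denote its output by $\hat\nu$.

\begin{theorem}\label{t:main}
For every $\eta\in(0,1)$ there is $a(\eta)<\infty$ with the following property. For every $B>0$, Algorithm~\ref{alg} can be run in time $N^{C(\eta,B)}$ so that, for every $a(\eta)$-thick graph, every $\nu$ and all strengths $\eta_e\ge\eta$,
\[
\PP(\hat\nu\text{ is the optimum of }G)\ge1-N^{-B}.
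\]
\end{theorem}

The proof is given in Appendices~\ref{a:cuts}--\ref{a:main}.

\section{Statistical Optimality}\label{s:stat}

Let $\kappa_{ij}$ be the smallest number of edges whose removal separates $i$ from $j$. Let $I=-\frac12\log(1-\eta^2)$.

\begin{theorem}\label{t:risk}
For every $\varepsilon\in(0,1)$ there is $a(\eta,\varepsilon)$ such that, on every $a(\eta,\varepsilon)$-thick graph and for all $i\ne j$,
\[
\PP(\hat\nu_i\hat\nu_j\ne\nu_i\nu_j)\le e^{-(1-\varepsilon)I\kappa_{ij}}+N^{-B}.
\]
When $\eta_e\equiv\eta$, every estimator of $\nu_i\nu_j$ has error at least $e^{-(1+\varepsilon)I\kappa_{ij}}$ for some $\nu$.
\end{theorem}

When the strength is known, one can attain the Bayes risk itself, up to a polynomially small error.

\begin{theorem}\label{t:post}
Suppose $\eta_e\equiv\eta$, $\nu$ is uniformly random, and $G$ is $a(\eta)$-thick. For every $B$, a polynomial-time algorithm produces a labeling whose conditional law given the signs has expected total variation distance at most $N^{-B}$ from the posterior.
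\end{theorem}

Combining these theorems with Proposition~\ref{p:nec} gives a statement with no structural hypothesis on $G$.

\begin{corollary}\label{c:gap}
For every $\eta\in(0,1)$ there are $q>0$ and $r<\infty$ such that the following hold on every graph, with $\eta_e\equiv\eta$.
\begin{enumerate}
\item[(a)] If some estimator classifies all pairs when each sign is revealed independently with probability $q$, then Theorems~\ref{t:main} and~\ref{t:post} apply to the full data.
\item[(b)] If some estimator classifies all pairs from one sign per edge, then a polynomial-time estimator with $r$ independent signs per edge has, for every pair, error at most the one-sign minimax error plus $N^{-B}$.
\end{enumerate}
\end{corollary}

\begin{remark}
A graph with poorly connected nodes can be pruned first. Fix a node $o$ and use percolation at rate $1/a$. Repeatedly delete any node whose simulated probability of connecting to $o$ is below $0.8$. With accurate simulation, what remains is $a$-thick. It contains every subgraph in which all nodes connect to $o$ with probability at least $0.85$. The theorems apply to this core.
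\end{remark}

\section{Conclusion}\label{s:end}

Balance alone makes the two meta-groups efficiently recoverable, on any graph, once there is a constant factor more data than is needed to classify all pairs. The result concerns feasibility: its constants and polynomial degree are far too large for practice. It treats the two meta-groups and not the finer communities of the BSBM.

Two questions remain open. We have not optimized $a(\eta)$, whereas the percolation lower bounds suggest the order $\eta^{-2}$. It would also be useful to match the Bayes risk for pairs that are connected only through poorly connected regions.

\begin{thebibliography}{99}\small
\bibitem{} Abbe, E., Bandeira, A., Bracher, A. and Singer, A. (2014). Decoding binary node labels from censored edge measurements. arXiv:1404.4749.
\bibitem{} Abbe, E. and Boix-Adser\`a, E. (2020). An information-percolation bound for spin synchronization on general graphs. \textit{Ann. Appl. Probab.} 30.
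\bibitem{} Abbe, E., Massouli\'e, L., Montanari, A., Sly, A. and Srivastava, N. (2018). Group synchronization on grids. \textit{Math. Stat. Learn.} 1.
\bibitem{} Arora, S., Barak, B. and Steurer, D. (2015). Subexponential algorithms for unique games and related problems. \textit{J. ACM} 62.
\bibitem{} Bilu, Y. and Linial, N. (2006). Lifts, discrepancy and nearly optimal spectral gap. \textit{Combinatorica} 26.
\bibitem{} Chen, Y., Tang, W. and Zhu, J. (2026). Balanced stochastic block model for community detection in signed networks. arXiv:2602.14942.
\bibitem{} Easo, P., Severo, F. and Tassion, V. (2025). Counting minimal cutsets and $p_c<1$. arXiv:2412.04539.
\bibitem{} Globerson, A., Roughgarden, T., Sontag, D. and Yildirim, C. (2015). How hard is inference for structured prediction? \textit{ICML}.
\bibitem{} Guruswami, V., Hsieh, J.-T., Kothari, P. and Manohar, P. (2023). Efficient algorithms for semirandom planted CSPs at the refutation threshold. arXiv:2309.16897.
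\bibitem{} Harary, F. (1953). On the notion of balance of a signed graph. \textit{Michigan Math. J.} 2.
\bibitem{} Hartarsky, I., Severo, F. and Teixeira, A. (2026). Weighted isoperimetry implies percolation. arXiv:2609.07768.
\bibitem{} Heimlicher, S., Lelarge, M. and Massouli\'e, L. (2012). Community detection in the labelled stochastic block model. arXiv:1209.2910.
\bibitem{} Jerrum, M. and Sinclair, A. (1993). Polynomial-time approximation algorithms for the Ising model. \textit{SIAM J. Comput.} 22.
\bibitem{} Karger, D. and Stein, C. (1996). A new approach to the minimum cut problem. \textit{J. ACM} 43.
\bibitem{} Makarychev, K., Makarychev, Y. and Vijayaraghavan, A. (2015). Correlation clustering with noisy partial information. \textit{COLT}.
\bibitem{} Mossel, E., Oleszkiewicz, K. and Sen, A. (2013). On reverse hypercontractivity. \textit{Geom. Funct. Anal.} 23.
\bibitem{} Mulmuley, K., Vazirani, U. and Vazirani, V. (1987). Matching is as easy as matrix inversion. \textit{Combinatorica} 7.
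\bibitem{} Polyanskiy, Y. and Wu, Y. (2020). Application of the information-percolation method to reconstruction problems on graphs. \textit{Math. Stat. Learn.} 2.
\bibitem{} R\"acke, H. (2002). Minimizing congestion in general networks. \textit{FOCS}.
\bibitem{} Tang, W. and Zhu, J. (2025). Population-level balance in signed networks. \textit{J. Amer. Statist. Assoc.} 120.
\bibitem{} Tropp, J. (2011). Freedman's inequality for matrix martingales. \textit{Electron. Commun. Probab.} 16.
\bibitem{} Yun, S.-Y. and Prouti\`ere, A. (2016). Optimal cluster recovery in the labeled stochastic block model. \textit{NeurIPS}.
\end{thebibliography}

\appendix

\section{Cuts in Thick Graphs}\label{a:cuts}

Throughout, $c$ and $C$ are positive constants depending only on $\eta$. The symbol $o(1)$ tends to zero as $a\to\infty$, uniformly in the graph. We take $a$ large and then $N$ large; bounded $N$ is handled by exhaustive search. \textit{Efficiently} means in polynomial time with failure probability at most $N^{-B}$ for any desired $B$. The running time may depend on $B$, but the required thickness does not.

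A \textit{bond} is a cut whose two sides are connected. Every cut of a connected graph is a disjoint union of bonds. Every cut of an $a$-thick graph has at least $a/2$ edges, and adding edges preserves thickness.

\begin{lemma}\label{l:bonds}
For each $\varepsilon>0$ and all large $a$, every $a$-thick graph satisfies
\begin{equation}\label{e:peierls}
\sum_{\text{bonds }\Pi\text{ separating }i,j}e^{-\varepsilon|\Pi|}\le\varepsilon\qquad\text{for all }i\ne j .
\end{equation}
Its bonds of size $O(\log N)$ can be listed efficiently. Conversely, a connected graph in which all these sums are at most $1/2$ is $(1/\varepsilon)$-thick.
\end{lemma}

\begin{proof}
The converse is a union bound. For the rest, consider a connected graph with $k$ dangling edges and possibly a distinguished node $o$. Suppose that at rate $1/a$ each node reaches $o$ or a kept dangling edge with probability at least $1/2$. We claim that at rate $1/\sqrt a$, any set of at most $k+1$ nodes lies in one cluster with probability at least
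\begin{equation}\label{e:side}
(8a)^{-4k/a-4}\big(1-(3/4)^{\lfloor\sqrt a\rfloor}\big)^{k+1}.
\end{equation}
This is $e^{-o(k)}$ when $k\ge\sqrt a/2$.

Work first at rate $1/a$, and grow a set $X$ from one node. If some node reaches $X$ with probability below $1/4$, then some such node has a neighbor that reaches $X$ with probability at least $1/4$. It therefore reaches $X$ with probability at least $1/(8a)$. Add it to $X$ and repeat.

With probability at least $1/4$, a given member of $X$ reaches $o$ or a kept dangling edge but no earlier member. Members for which this happens lie in different clusters. Hence $|X|/4\le k/a+1$. At the end, every node reaches $X$ with probability at least $1/4$. At rate $1/\sqrt a$, it fails to do so with probability at most $(3/4)^{\lfloor\sqrt a\rfloor}$. Harris's inequality gives \eqref{e:side}.

Now let $\Pi$ separate $i,j$, and apply the claim to each side. At rate $1/\sqrt a$, with probability $e^{-o(|\Pi|)}$, the set $\Pi$ is closed and equals the set of edges between the clusters of $i$ and $j$. These events are disjoint, and $|\Pi|\ge a/2$. This proves \eqref{e:peierls}. Repeated sampling lists the short bonds.
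\end{proof}

\begin{lemma}\label{l:linked}
In a connected block of an $a$-thick graph $H$, a loose set can be found efficiently if one exists. A linked block is $a_1$-thick, where $a_1\to\infty$ as $a\to\infty$, and all its cuts have at least $\sqrt a/2$ edges.
\end{lemma}

\begin{proof}
A nonempty proper subset of the block has $m(S)+y(S)\ge a/2$. So a minor set that is not loose has $y(S)\ge\sqrt a/2$.

If a loose set exists, then some loose set is a side of a bond. Indeed, by subadditivity of the square root, one of its components $S$ is loose. If a component of $x\setminus S$ has at least half the total mass, the complement of that component is loose. Otherwise all components of $x\setminus S$ are minor, and subadditivity makes one of them loose.

Consider the following process. Percolate the block at rate $1/\sqrt a$. While there are several clusters and one has mass below $\ell^2$, select a cluster of least mass and contract a uniformly random edge of the block leaving it.

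Fix a bond $\Pi$ of size $k$ whose sides both have positive mass. On each side, identify all ends of ports with $o$ and apply \eqref{e:side}. With probability at least $e^{-k/\sqrt a}$ times the square of \eqref{e:side}, $\Pi$ is closed and every end of $\Pi$ lies in a cluster of positive mass. The clusters of zero mass are then absorbed without contracting an edge of $\Pi$.

From then on, follow the process until a loose cluster is selected, or the minor side of $\Pi$ is a cluster, or the process ends. Before that time, each selected cluster is a proper subset of a side. If its mass is in $[2^j,2^{j+1})$, it has $D\ge D_j:=\max\{2^{j/2},\sqrt a/2\}$ outgoing edges. Suppose $b<D$ of them are in $\Pi$. The step avoids $\Pi$ with probability
\[
1-b/D\ge e^{-2b/\sqrt D},
\]
as one checks separately for $b\le D/2$ and $b>D/2$. The mass of the selected cluster at least doubles. So each end of $\Pi$ is charged at most once for each $j$, and all these steps avoid $\Pi$ with probability at least
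\[
\exp\Big(-4k\sum_{j\ge0}D_j^{-1/2}\Big)=e^{-o(k)}.
\]

If $\Pi$ has a loose side, then $k<\ell$. Thus, with probability $N^{-O(1)}$, either a cluster is loose or $\Pi$ survives in the final contracted graph. In the second case all masses are at least $\ell^2$, so a minimum cut of that graph gives a loose set. Repetition proves the first assertion.

Suppose the block is linked, and fix $i,j$ and $k$. Each bond as above that separates $i,j$ appears with probability $e^{-o(k)}$ in one of two ways.
\begin{itemize}
\item Its minor side is a cluster of mass at most $k^2$ containing $i$ or $j$, after the zero masses are absorbed. A run has at most $2k^2$ such clusters.
\item It is a cut of the final graph, which is $\ell$-edge-connected. Such a graph has at most $N^{\lceil2k/\ell\rceil}\le e^{3k/a}$ cuts of size $k\ge\ell$ (Karger and Stein, 1996).
\end{itemize}
Hence there are $e^{o(k)}$ such bonds. A bond with a side of mass zero is a bond of $H$, and these are controlled by \eqref{e:peierls}. Since $k\ge\sqrt a/2$, the converse in Lemma~\ref{l:bonds} applies with $\varepsilon=o(1)$.
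\end{proof}

\section{Tracking the Optimum}

Write $s_e=A_e\nu_i\nu_j$. The \textit{wall} of a labeling $\sigma$ is the cut formed by the edges with $\sigma_i\sigma_j\ne\nu_i\nu_j$. For $t\in(0,1]$, call random signs \textit{$t$-reliable}, and a random edge set $W$ \textit{$t$-rare}, if for every edge set $F$, respectively,
\[
\E e^{-t\sum_{e\in F}s_e}\le e^{-t^2|F|},\qquad \E e^{t|W\cap F|}\le e^{t|F|/10}.
\]
We use four elementary facts. Independent signs of strength at least $\eta/2$ are $(\eta/3)$-reliable. Reliability passes to smaller $t$, by Jensen's inequality. Two $t$-reliable families are together $(t/2)$-reliable under any dependence, by the Cauchy--Schwarz inequality. Signs whose set of errors is $t$-rare are $(t/2)$-reliable.

\begin{lemma}\label{l:track}
Fix $t$. Suppose the graphs below are sufficiently thick and their signs are $t$-reliable.
\begin{enumerate}
\item[(a)] The wall of the optimum is $(t^2/2)$-rare.
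\item[(b)] If $H_0\subseteq H_1$ have the same nodes and agree on their common signs, either optimum can be computed efficiently from the other.
\item[(c)] (Transfer.) If $H'\subseteq H$, the optimum of $H'$ can be computed efficiently from that of $H$. The two graphs may carry different signs.
\item[(d)] (Gluing.) Suppose we have the optima of some linked blocks of an $a$-thick graph, and a guess of each $\nu_{r_x}$. Suppose that, up to a common sign, the set $J$ of blocks with wrong guesses satisfies
\begin{equation}\label{e:J}
\PP(X\subseteq J)\le e^{-c\sqrt a\,|X|}\quad\text{for every set $X$ of blocks}.
\end{equation}
Then the optimum of any thick subgraph on nodes of these blocks can be computed efficiently.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each bond in the wall $W$ has $\sum_\Pi s_e\le0$, since otherwise flipping it lowers the cost. For given disjoint bonds, all these inequalities hold with probability at most $\prod e^{-t^2|\Pi|}$. Put $t'=t^2/2$. Expanding a product over a decomposition of $W$ gives
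\[
\E e^{t'|W\cap F|}\le\exp\Big\{\sum_\Pi e^{-t^2|\Pi|}\big(e^{t'|\Pi\cap F|}-1\big)\Big\}
\le\exp\Big\{t'\sum_{e\in F}\sum_{\Pi\ni e}e^{-t'|\Pi|}\Big\}.
\]
Now use \eqref{e:peierls} for the two ends of $e$.

(b) Add or delete one edge $e$ at a time. The optima before and after differ by a disjoint union of bonds of the larger graph. A bond avoiding $e$ changes their costs by opposite nonzero amounts, which contradicts the optimality of one of them. So the optima coincide or differ by a single bond $\Pi\ni e$.

The two walls cover $\Pi\setminus\{e\}$, so one covers half of it. By (a), this has probability at most $2e^{-0.4t'(|\Pi|-1)}$ for a given $\Pi$. By \eqref{e:peierls}, the size of $\Pi$ is $O(\log N)$ except with probability $N^{-B}$. It suffices to try every short bond.

(c) Give each edge of $H'$ a parallel copy, signed according to the optimum of $H$. That labeling is the optimum of the copies, which are reliable by (a). Using (b), add the edges of $H'$ and then delete the copies.

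(d) Add a node $o$ whose true label is the common sign. Join it to each $r_x$ by $b=\lfloor a^{1/4}\rfloor$ parallel edges carrying the guess. The blocks and these edges form a thick graph, by Lemmas~\ref{l:bonds} and~\ref{l:linked}, and its optimum is immediate. If a set $F$ contains $f_x\le b$ new edges at $x$, then \eqref{e:J} gives
\[
\E e^{\sum_{x\in J}f_x}\le\prod_x\big\{1+e^{-c\sqrt a}(e^{f_x}-1)\big\}\le e^{|F|/10}.
\]
So the new signs are reliable. Add the edges between the blocks using (b), and apply (c).
\end{proof}

Fix an order of the bonds, and decompose each cut greedily in that order.

\begin{lemma}\label{l:dom}
On a connected graph with independent signs of strength at least $\eta'$, the bonds in the wall of the optimum are stochastically dominated by a family containing each bond $\Pi$ independently with probability $(1-\eta'^2)^{|\Pi|/2}$.
\end{lemma}

\begin{proof}
Let $W$ be a cut and let $\Pi$ be a bond disjoint from it. Condition on the signs outside $\Pi$. Let $\mathcal U$ be the family of error sets on $\Pi$ for which the wall is $W$.

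Each $U\in\mathcal U$ is the set of edges of $\Pi$ violated by the optimum, so $|U|\le|\Pi|/2$. Correcting a violated sign preserves the optimum, so $\mathcal U$ is closed under taking subsets. By flipping one side of $\Pi$, the wall is $W\cup\Pi$ exactly when the complement of the error set is in $\mathcal U$.

Let $p=(1-\eta')/2$, and let $\mu_p$ be the product measure of density $p$. By monotonicity, the conditional probability of wall $W\cup\Pi$ is at most
\[
\mu_{1-p}(\mathcal U)\le\{4p(1-p)\}^{|\Pi|/2}\mu_{1/2}(\mathcal U),
\]
and that of wall $W$ is at least $\mu_{1/2}(\mathcal U)$.

Removing a bond from a greedy decomposition leaves the greedy decomposition of the remaining cut. Hence the probability that $\Pi$ is used, given the status of all other bonds, is at most $(1-\eta'^2)^{|\Pi|/2}$. Sequential coupling proves the lemma.
\end{proof}

\section{The Merging Step}

\begin{proposition}\label{p:merge}
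Let an $a$-thick graph be partitioned into at least two linked blocks with at most $2M$ crossing edges, where $\log N<M\le N$. Without looking at the signs, one can efficiently find a profitable set $S$ with one of the following properties.
\begin{enumerate}
\item[(i)] $S$ is small: $e(S)\le\log^{52}M$.
\item[(ii)] $S$ is a union of blocks. For any independent signs of strength at least $\eta/2$, with probability at least $3/4$ the wrong guesses from \eqref{e:sdp} on these blocks are, up to a common sign, contained in a random set $J$ satisfying \eqref{e:J}.
\end{enumerate}
\end{proposition}

The proof has seven steps. It runs three tests, each of which can return a small set. If none does, we obtain (ii). Fix $\theta=\eta/C_0$, where $C_0$ is a large absolute constant.

\paragraph{Step 1: an expanding family.}
Contract the blocks and decompose the resulting graph as follows. Detach any block $x$ with fewer than $d_x/4$ edges in its current piece. Cut a piece whenever Cheeger's algorithm finds a cut of conductance at most $1/(4\log_2 4M)$.

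The first rule deletes fewer than $\sum_xd_x/4$ edges. For the second, charge the side with the smaller sum of $d_x$. Each block is charged at most $\log_24M$ times, so at most $\sum_xd_x/4$ edges are deleted. Therefore some piece $\Gamma$ retains an edge. Its degrees satisfy $k_x\ge d_x/4\ge a/8$, and its normalized Laplacian has spectral gap at least $c/\log^2M$.

From now on, edges and volumes refer to $\Gamma$. By \eqref{e:carve}, a nonempty set $U$ of blocks with $e(U)\ge c\vol(U)$ is profitable when $a$ is large. In particular, $\Gamma$ is profitable.

We will also use the following count. Given $X$, the number of sets $U\supseteq X$ of volume $v$ whose components all meet $X$ is $e^{o(v)}$. Indeed, explore the $v$ half-edges of $U$ starting from $X$, and record the at most $8v/a$ that discover a new block.

\paragraph{Step 2: two tests for dense sets.}
The first test enumerates connected sets with $\vol(U)\le C_1\log M$ and returns one with $e(U)>\alpha^2\vol(U)/16$, if there is one. The constants $\alpha$ and $C_1$ are chosen in Step 6.

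The second test is a heat-kernel argument as in Arora et al.\ (2015). Write $\|f\|^2=\sum_xk_xf_x^2$ and $\En(f)=\sum_e(\nabla_ef)^2$. Let $\psi_i$ be orthonormal eigenfunctions of the normalized Laplacian, with eigenvalues $\lambda_i$. Put $\Lambda=\log^{17}M$. We either find a small profitable set or conclude that
\begin{equation}\label{e:deloc}
\sum_{\lambda_i\le1/64}\psi_i(x)^2\le1/\Lambda\qquad\text{for all }x.
\end{equation}

Suppose this fails at $x$. Let $f_t$ be the density, relative to the degrees, of the lazy walk from $x$. Then
\[
\|f_0\|^2\le1,\qquad \|f_t\|^2\ge(63/64)^t/\Lambda,\qquad \|f_{t+1}\|^2\le\|f_t\|^2-\En(f_t)/2 .
\]
So some $t\le64\log\Lambda+2$ has $\En(f_t)\le\|f_t\|^2/16$ and $\|f_t\|^2\ge\Lambda^{-3}$. The test searches for such $x,t$. The function $(f_t-\|f_t\|^2/4)_+$ then has Rayleigh quotient at most $1/8$ and support of volume at most $4\Lambda^3$. Cheeger's sweep gives a level set $U$ with boundary at most $\vol(U)/2$, which is small and profitable.

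We may thus assume \eqref{e:deloc}, which also gives $\vol(\Gamma)\ge\Lambda$. The vectors $u_e=(\nabla_e\psi_i/\sqrt{\lambda_i})_{0<\lambda_i\le1/64}$ satisfy
\begin{equation}\label{e:lev}
\sum_eu_eu_e^\top=\mathrm{Id},\qquad \|u_e\|^2\le\tau:=C\log^{-15}M .
\end{equation}

\paragraph{Step 3: independent packets.}
Fix a minor side for each bond of each block. Call a node \textit{suspect} if it lies on the minor side of a bond in the decomposition of its block's wall. There is a sign $g_x$ such that $\sigma^x_i=g_x\nu_i$ at all other nodes of $x$.

Define \textit{packets based at $x$} as follows. Each bond $\Pi$ of $x$ with $|\Pi|<\ell$ gives a packet of weight $|\Pi|$, consisting of the edges of $\Gamma$ with an end on its minor side. Empty packets are omitted. There is also a \textit{full packet} of weight $\lceil\sqrt{k_x}\rceil$, consisting of all edges at $x$. A packet $F$ of weight $y_F$ satisfies $|F|\le y_F^2$, by linkedness, and $y_F\ge\sqrt a/3$.

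A bond separates each node on its minor side from at least half the ports. Averaging \eqref{e:peierls} over ports therefore gives, for every fixed $\varepsilon>0$,
\begin{equation}\label{e:packets}
\max_e\sum_{F\ni e}e^{-\varepsilon y_F}=o(1).
\end{equation}

Let $\xi_e=s_e-\E s_e$. Visit the blocks in order. \textit{Mark} $x$ if the sum of $\xi_e$ over its edges to blocks not already marked is below $-\theta k_x$. Condition on the past and on all signs at marked blocks. The remaining constraints are increasing events in $s$. So, by Harris's and Hoeffding's inequalities, $x$ is marked with conditional probability at most $e^{-\theta^2k_x/2}$.

We claim that for some $c_0=c_0(\eta)>0$ there is a coupling in which packets are \textit{present} independently with probabilities $e^{-c_0y_F}$, and the following hold with probability at least $0.99$.
\begin{enumerate}
\item[(P1)] An edge with a suspect end in $x$ lies in a present packet based at $x$.
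\item[(P2)] If the full packet at $x$ is absent, then $x$ is unmarked and at most $\theta k_x$ edges have a suspect end in $x$.
\end{enumerate}

By Lemma~\ref{l:dom}, the wall bonds are dominated by independent ones with probabilities $e^{-c_1|\Pi|}$, where $c_1=\eta^2/8$. A bond of size at least $\ell$ occurs with probability at most $Ne^{-c_1\ell/2}\le0.01$.

Say that $x$ \textit{overflows} if the packets of its dominating bonds have total size above $\theta k_x$. We have $|F|\le y_F\sqrt{k_x}$. So an exponential moment at $c_1/(2\sqrt{k_x})$, with \eqref{e:packets}, bounds the probability of overflow by $e^{-c_1\theta\sqrt{k_x}/4}$. Conditional on no overflow, the bonds are dominated by their unconditional law, by Harris's inequality. We can therefore cover them by a family with that law, independent of the overflow indicator; on overflow we draw this family afresh.

Include the full packet on overflow or on a dominating independent mark. Marks depend on different edges from the block optima. Raising the probabilities to $e^{-c_0y_F}$ proves the claim.

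\paragraph{Step 4: infection and the third test.}
Infect blocks one at a time. A block $x$ may be infected if at least $\theta k_x$ of its edges lead to infected blocks or lie in present packets based at their other end.

Assign each half-edge to the first present packet that contains its edge and is based at the other end, if there is one. Let $h_F(U)$ count the half-edges at $U$ assigned to $F$, and set
\[
\Psi(U)=e(U)+\sum_F\big(h_F(U)-18y_F\big)_+-\tfrac\theta2\vol(U).
\]
\textit{Halt} just before an infection that would create an infected subset with $\Psi>0$. Since $\Psi$ is supermodular, this can be checked in polynomial time. Let $\mathcal I$ be the final infected set.

Suppose $X\subseteq\mathcal I$, and let $U$ be the union of the components of $\mathcal I$ meeting $X$. The infection rule gives $\theta\vol(U)\le e(U)+\sum_Fh_F(U)$. Since $\Psi(U)\le0$, the present packets meeting edges at $U$ have total weight at least $\theta\vol(U)/36$. For a fixed $U$ of volume $v$, an exponential moment at $c_0/2$ and \eqref{e:packets} bound this probability by $e^{-c_0\theta v/72+o(v)}$. The count in Step 1 now gives
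\begin{equation}\label{e:inf}
\PP(X\subseteq\mathcal I)\le e^{-c\vol(X)}.
\end{equation}

An \textit{object} is a packet or a block. A block $x$ has weight $k_x$ and consists of its incident edges. An object is \textit{active} if it is a present packet or an infected block. By \eqref{e:inf} and the Cauchy--Schwarz inequality, distinct objects of total weight $w$ are all active with probability at most $e^{-c_2w}$.

Group active objects into \textit{clusters} by chains of shared edges. For an edge set $D$, let $K(D)$ count the edges in clusters that meet $D$. Put
\[
\rho=\max_e\sum_{\text{objects containing }e}y^2e^{-c_2y/2}=o(1),
\]
where $y$ is the weight of the object. We claim that for every integer $k\ge1$,
\begin{equation}\label{e:mom}
\E K(D)^k\le\sum_{w\ge\sqrt a/3}e^{-c_2w/2}\big(2\rho|D|+2w^2\big)^k .
\end{equation}

To see this, connect $k$ counted edges to $D$ in succession. Each either lies in an object already chosen, or is reached by a chain of new objects starting from $D$ or from an edge of a chosen object. Fix the final total weight $w$. The chosen objects have at most $w^2$ edges. Assign the factor $e^{-c_2y/2}$ to each object, leaving the factor $e^{-c_2w/2}$ outside. Chains from a given edge, including the choice of their last edge, contribute at most $\sum_{r\ge1}\rho^r\le2\rho$. Each of the $k$ stages thus contributes at most $w^2+2\rho(|D|+w^2)$. This proves \eqref{e:mom}.

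Taking $k=2$ gives $\E K(\{e\})^2=o(1)$. By Minkowski's inequality, the right side of \eqref{e:mom} is at most $(2\rho|D|+Ck^2)^k$. Take $k=\lceil20\log M\rceil$ and $L=C\log^2M$. Except with probability $O(M^{-19})$,
\begin{equation}\label{e:small}
K(\{e\})\le L\quad\text{and}\quad K(\text{edges at }x)\le6\rho k_x+L\qquad\text{for all }e,x.
\end{equation}

Suppose \eqref{e:small} holds and the process halts at $x$. At least $\theta k_x$ edges at $x$ lie in active objects, so $k_x\le CL$. Take $U\subseteq\mathcal I\cup\{x\}$ with $\Psi(U)>0$. Keep only $x$ and the blocks whose clusters meet an edge at $x$. The function $\Psi$ is additive between the kept and discarded parts, and is nonpositive on the latter. So we still have $\Psi(U)>0$, and now $\vol(U)\le CL$.

Call $F$ \textit{heavy} if $h_F(U)>18y_F$. Let $S$ be the union of the blocks in $U$ and the minor sides of the heavy packets, taking the whole base for a full packet. Each edge is counted at most three times in $e(U)+\sum_{\text{heavy}}h_F(U)$. A heavy packet adds at most $12y_F$ to the sum in \eqref{e:carve}. Thus \eqref{e:carve} is at most
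\[
12\sum_{x\in U}\sqrt{k_x}-\frac23\Big\{e(U)+\sum_{\text{heavy}}\big(h_F(U)-18y_F\big)\Big\}\le\Big(o(1)-\frac\theta3\Big)\vol(U)\le-1 .
\]
Also $\sum_{\text{heavy}}y_F\le\vol(U)$, so $S$ contains at most $CL^2$ ends of ports. Hence $S$ is small and profitable.

The law of the packets is known and does not involve the observed signs. The third test simulates it $N^{12}$ times and returns such an $S$ if one appears. If halting has probability at least $M^{-10}$, the test succeeds except with probability $e^{-N}$. We may therefore assume that halting has probability below $M^{-10}$.

\paragraph{Step 5: clusters carry little low-frequency energy.}
Run the infection without halting. Let $Z_e$ be the square of the number of edges in the cluster containing $e$, or zero if there is none. This is increasing in the packet indicators $\zeta_1,\zeta_2,\ldots$, and $\E Z_e\le o(1)+O(M^{-8})$. Let $\mathcal G$ be the event that all clusters have at most $L$ edges, so $\PP(\mathcal G^c)\le2M^{-10}$. We show that, with probability tending to one as $M\to\infty$,
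\begin{equation}\label{e:low}
Y:=\sum_eZ_eu_eu_e^\top\preceq\theta\,\mathrm{Id}.
\end{equation}

We use the matrix Freedman inequality (Tropp, 2011). For a symmetric matrix martingale of dimension $d$, started at zero and with increments of norm at most $R$, the probability that its top eigenvalue reaches $t$ while its predictable variation has norm at most $v$ is at most $d\exp\{-t^2/(2v+2Rt/3)\}$.

Let $\E_i$ denote expectation given $\zeta_1,\ldots,\zeta_{i-1}$, and let $p_i=\E\zeta_i$. Let $\Delta_i=\sum_e\Delta_{ie}u_eu_e^\top$ be the change in $Y$ when $\zeta_i$ goes from $0$ to $1$. Then $\Delta_{ie}\ge0$ and
\[
Y-\E Y=\sum_i(\zeta_i-p_i)\,\E_i\Delta_i .
\]
Split $\Delta_i=\Delta_i'+\Delta_i''$ according to whether or not the configuration with $\zeta_i=1$ lies in $\mathcal G$.

A cluster with $r$ edges has at most $3r$ packets whose removal changes some $Z_e$. Indeed, keep one packet for each edge and base that are covered, and at most $r$ more to preserve connectivity. The $\Delta''$ part is therefore at most a positive semidefinite matrix of expected trace
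\[
\E\sum_i\zeta_i\operatorname{tr}\Delta_i''=O(M^4)\,\PP(\mathcal G^c),
\]
which is negligible.

For the other part, $\|\Delta_i'\|\le L^3\tau$ and $\sum_i\zeta_i\Delta_{ie}'\le3L^3$ always. Put
\[
R_e=\sum_ip_i\E_i\Delta_{ie}'=\sum_i\E_i(\zeta_i\Delta_{ie}').
\]
Every tail of this sum has conditional expectation at most $3L^3$. Expanding over ordered indices gives Garsia's bound $\E R_e^k\le k!(3L^3)^k$. So $\max_eR_e\le CL^3\log M$ with probability tending to one. The predictable variation then has norm at most $L^3\tau\max_eR_e=O(\log^{-2}M)$, by \eqref{e:lev}. Freedman's inequality proves \eqref{e:low}.

\paragraph{Step 6: noise on the crossing edges.}
Let $\Xi_{xx'}$ be the sum of $\xi_e$ over edges between $x$ and $x'$. With probability tending to one as $M\to\infty$, the following hold for all $h$, and all $g$ in the span of the $\psi_i$ with $\lambda_i\le1/64$:
\begin{equation}\label{e:noise}
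\begin{gathered}
\Big|\sum_e\xi_e(\nabla_eg)^2\Big|\le\theta\En(g),\qquad
\Big|\sum_e\xi_e\nabla_eg\,\nabla_eh\Big|\le\theta\En(g)^{1/2}\|h\|,\\
|h^\top\Xi h|\le\theta\|h\|^2 .
\end{gathered}
\end{equation}

The first bound follows from \eqref{e:lev} and Freedman's inequality.

For the second, orient the edges and put $w_x=k_x^{-1/2}\sum_{e\text{ with tail }x}\xi_eu_e$. These vectors are independent, and $\E\sum_xw_xw_x^\top\preceq(8/a)\mathrm{Id}$. By bounded differences, all of them have $\|w_x\|^2\le C\tau\log M$ with probability tending to one. Freedman's inequality for the truncated summands gives $\sum_xw_xw_x^\top\preceq(16/a)\mathrm{Id}$. Do the same for heads, and apply the Cauchy--Schwarz inequality.

For the third, we first show that
\begin{equation}\label{e:disc}
|1_S^\top\Xi1_{S'}|\le\alpha\sqrt{\vol(S)\vol(S')}\qquad\text{for all sets of blocks }S,S'.
\end{equation}
By the Cauchy--Schwarz inequality we may assume that $U=S\cup S'$ is connected, and by symmetry that $\vol(S)\le\vol(S')$. If $\vol(S)\le\alpha^2\vol(S')/4$, the trivial bound $2\vol(S)$ suffices. Otherwise it is enough to bound the left side by $\alpha^2v/4$, where $v=\vol(U)$. For $v\le C_1\log M$, the first test gives this, since the left side is at most $4e(U)$. For larger $v$, it fails with probability at most $2e^{-\alpha^4v/64}$ by Hoeffding's inequality. There are at most $4Me^{o(v)}$ choices of $S,S'$, so a large $C_1$ proves \eqref{e:disc}.

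Bilu and Linial (2006, Lemma 3.3) prove the following. A symmetric matrix with zero diagonal, absolute row sums at most $2$, and bilinear form at most $\alpha\|u\|\|v\|$ in absolute value on $0/1$ vectors has norm $O(\alpha(1+\log(2/\alpha)))$. Apply this after replacing each $x$ by $k_x$ copies, with entries $\Xi_{xx'}/(k_xk_{x'})$. The hypothesis follows from \eqref{e:disc} by random rounding and Jensen's inequality. A small $\alpha$ gives the third bound.

\paragraph{Step 7: the semidefinite program.}
Assume (P1), (P2), $\mathcal G$, \eqref{e:low}, \eqref{e:noise} and no halting. Together these have probability at least $0.9$. Let $Q$ consist of the infected blocks and the bases of present full packets. Let $D$ be the set of edges that touch $Q$ or have a suspect end. Let $E^\circ$ be the set of edges that do not touch $Q$.

Every $e\in D$ has $Z_e\ge1$. A block outside $Q$ has at most $2\theta k_x$ edges in $D$. The edges touching a component of $Q$ lie in one cluster. In particular $Q\ne\Gamma$, since $\vol(\Gamma)\ge\Lambda$.

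Take a feasible solution of \eqref{e:sdp} within $M^{-10}$ of optimal, and multiply each $v_x$ by $g_x$. The coefficient of $e$ then equals $s_e$ unless $e$ has a suspect end.

We build a competitor. Set all vectors outside $Q$ equal to one unit vector $v_0$. For each component $U$ of $Q$, let $b_U$ be the outer end of a uniformly random boundary edge. Move the vectors of $U$ by an isometry sending $v_{b_U}$ to $v_0$, using mutually orthogonal complements of $v_0$ for different components.

The competitor is feasible. Consider two blocks in $U$ and a third block $z$ outside it. Their constraints are affine in the new inner product of $z$ with $v_0$, and at the values $\pm1$ they are old constraints involving $b_U$. If no two of three blocks lie in the same component, their inner products are those of independent random signs, so the constraints again hold.

Inner products within $U$ are unchanged. On a boundary edge with outer end $b$, the constraints in \eqref{e:sdp} bound the change by $\frac12\|v_b-v_{b_U}\|^2$.

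Define $f_x=v_x$ outside $Q$. On a component $U$, let $f$ be the mean of $v_b$ over its boundary edges. Write $\En_D$ for the energy on $D$, and apply all earlier bounds coordinatewise. Averaging the comparison over the $b_U$ gives
\begin{equation}\label{e:opt}
\sum_{e\in E^\circ}s_e\|\nabla_ef\|^2\le2\En_D(f)+2M^{-10}.
\end{equation}

Write $f=g+h$, where $g$ is the projection onto eigenvalues at most $1/64$. Then $\En(g)\le\En(f)$ and $\|h\|^2\le64\En(f)$. Let $h^\circ$ equal $h$ outside $Q$ and zero on $Q$. By \eqref{e:low} and the degree bound for $D$,
\[
\En_D(g)\le\sum_eZ_e\|\nabla_eg\|^2\le\theta\En(f),\qquad \En_D(h^\circ)\le256\,\theta\En(f).
\]

Obtain $\tilde g$ from $g$ by replacing it on each component of $Q$ by one of its values there. The Cauchy--Schwarz inequality along paths in each component gives $\En_D(\tilde g)\le\sum_eZ_e\|\nabla_eg\|^2$. Among functions that agree with $f$ outside $Q$ and are constant on components of $Q$, the function $f$ minimizes $\En_D$. Therefore
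\[
\En_D(f)\le\En_D(\tilde g+h^\circ)=O(\theta)\En(f).
\]
Here and in the rest of this step, implied constants are absolute.

On $E^\circ$ we have $\nabla f=\nabla(g+h^\circ)$, and all other edges are in $D$. So the left side of \eqref{e:opt} is at least
\[
\Big(\frac\eta2-O(\theta)\Big)\En(f)+\sum_e\xi_e\|\nabla_e(g+h^\circ)\|^2 .
\]
Expand the last sum. All terms are controlled by \eqref{e:noise}, except for $\sum_x\|h_x^\circ\|^2\sum_{e\ni x}\xi_e$. A block outside $Q$ is unmarked and has fewer than $\theta k_x$ edges to marked blocks. Hence $\sum_{e\ni x}\xi_e\ge-3\theta k_x$ there, and the whole sum is at least $-O(\theta)\En(f)$.

For large $C_0$, \eqref{e:opt} now gives $\En(f)\le8M^{-10}/\eta$. Since $\Gamma$ is connected, the vectors outside $Q$ are within $CM^{-4}$ of one another. With probability at least $0.99$, the hyperplane gives them all the same sign.

Up to that sign, a guess can be wrong only if $x\in\mathcal I$, or the full packet at $x$ is present, or $r_x$ is suspect. The first set satisfies \eqref{e:J} by \eqref{e:inf}. Each of the other two has independent indicators of mean at most $e^{-c\sqrt a}$; for the last, use Lemma~\ref{l:dom} and the averaging behind \eqref{e:packets}. One of the three sets contains a third of any subset of their union. So the union $J$ satisfies \eqref{e:J} with a smaller $c$. This proves (ii), with $S$ the union of the blocks of $\Gamma$. \qed

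\section{Proof of Theorem~\ref{t:main}}\label{a:main}

For large $a$, the potential $\Phi$ lies between the number of crossing edges and twice that number. It starts at no more than $2M$ and decreases by at least one in each round. So a call has at most $2M$ rounds and never has more than $2M$ crossing edges. If $M\le\log N$, there are polynomially many vectors of guesses. One has no errors, and Lemma~\ref{l:track}(d) applies to it.

Along the recursion, $M$ takes the values $N$, $\log^{52}N$ and $(52\log\log N)^{52}\le\log N$. There are thus at most three levels. By Lemma~\ref{l:linked}, every graph that occurs is as thick as required once $a(\eta)$ is large. These graphs are chosen independently of the signs. Every starting part of a recursive call lies in a solved block, as does every new block outside $S$. So transfer applies wherever the algorithm uses it.

It remains to solve a new block $H'$ inside a set of type (ii), where the guarantee holds only with constant probability. A \textit{trial} has four stages.
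\begin{enumerate}
\item Flip each observed sign independently with probability $1/4$. The perturbed signs are independent and have strength at least $\eta/2$.
\item Obtain the optima of the old blocks for the perturbed signs by transfer.
\item Solve \eqref{e:sdp} and glue, to obtain a candidate optimum of $H'$ for the perturbed signs.
\item Transfer this candidate back to the observed signs.
\end{enumerate}

Let $\varphi$ be the probability that stage 3 succeeds, given the perturbed signs and correct block optima. Then $\E\varphi\ge1/2$. This follows from Proposition~\ref{p:merge} and Lemma~\ref{l:track}(d), where for the analysis we replace the guesses by correct ones on the exceptional event.

Let $P$ be the perturbation kernel, and let $\mu'$ be the product law of the perturbed signs. In each coordinate, $P(x,\cdot)\ge\frac14\mu'(\cdot)$. Hence $P=P'T$, where $T$ resamples each coordinate from $\mu'$ with probability $1/4$, and $P'$ is a Markov kernel carrying the law of the observed signs to $\mu'$.

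Mossel et al.\ (2013) prove, for every product measure and resampling probability $1-e^{-t}$, that $\|T\varphi\|_q\ge\|\varphi\|_p$ whenever $\varphi\ge0$, $q<p<1$ and $e^t\ge(1-q)/(1-p)$. Take $p=1/7$ and $q=-1/7$. With Jensen's inequality for $P'$,
\[
\E(P\varphi)^{-1/7}\le\E(T\varphi)^{-1/7}\le\big(\E\varphi^{1/7}\big)^{-1}\le2 .
\]
Thus $P\varphi\ge N^{-7B'}$, except for a set of observed signs of probability $2N^{-B'}$.

Run $N^{7B'+1}$ trials and keep the candidate of least observed cost. Stage 3 succeeds in some trial, except with probability $2N^{-B'}+e^{-N}$. The transfers in stages 2 and 4 can be made to succeed on correct inputs in all trials, with any prescribed polynomially small failure probability. Failed trials do no harm, since no candidate beats the optimum. A union bound over the polynomially many operations completes the proof. \qed

\section{Proofs of the Statistical Results}

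\begin{proof}[Proof of Proposition~\ref{p:nec}]
Take $\nu$ uniformly random. If the revealed edges do not connect $i$ and $j$, then $\nu_i\nu_j$ is independent of the data. The error is therefore at least half the disconnection probability, which proves (a). For (b), generate each sign by revealing $\nu_i\nu_j$ with probability $\eta$ and tossing a fair coin otherwise. Then argue in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:risk}]
If the optimum errs on $i,j$, its wall contains a bond $\Pi$ that separates them and has $\sum_\Pi s_e\le0$. Chernoff's bound gives this probability at most $e^{-I|\Pi|}$. Sum over bonds, using $|\Pi|\ge\kappa_{ij}$ and \eqref{e:peierls}.

For the lower bound, compare $\nu$ with its flip across a minimum cut between $i$ and $j$. Every test errs under one of them with probability at least
\[
\tfrac12\PP\{\mathrm{Bin}(\kappa_{ij},(1-\eta)/2)\ge\kappa_{ij}/2\}=e^{-(1+o(1))I\kappa_{ij}},
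\]
since $\kappa_{ij}\ge a/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:post}]
Identify labelings that differ by a global sign. Let $\pi_t\propto e^{-t\cdot\mathrm{cost}}$ for $t\ge t_0=\log\frac{1+\eta}{1-\eta}$. The posterior is $\pi_{t_0}$ without the tie-breaking terms. Let $\pi$ be any one of these measures.

Let $F$ be a disjoint union of bonds. Flipping $F$ shows that the wall of a sample from $\pi$ contains $F$ with probability at most
\[
\E\min\{1,e^{-t(\sum_Fs_e-1)}\}\le e^{t_0/2}e^{-I|F|}\le e^{-I|F|/2}.
\]
The proof of Lemma~\ref{l:track}(a) shows that this wall is rare. Let $\mathcal L$ list the bonds of size at most $B'\log N$. Let $\delta$ be the probability, given the signs, that two independent samples differ by a cut containing a bond outside $\mathcal L$. As in Lemma~\ref{l:track}(b), $\E\delta$ is below any prescribed power of $1/N$ when $B'$ is large.

Consider the lazy Metropolis chain that proposes flipping a uniform member of $\mathcal L$. We use the canonical paths of Jerrum and Sinclair (1993). Join $\sigma$ to $\sigma'$ by flipping the bonds of their difference in order. For a state $\omega$ on this path, put $\omega'=\sigma\sigma'\omega$. The bonds are disjoint, so $\pi(\sigma)\pi(\sigma')=\pi(\omega)\pi(\omega')$. The same identity holds at the next state. A transition and $\omega'$ together determine $\sigma$ and $\sigma'$. Therefore, with $\mathcal D$ the Dirichlet form,
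\[
\operatorname{Var}_\pi f\le2N|\mathcal L|\,\mathcal D(f)+\delta(\max f-\min f)^2 .
\]
A lazy step lowers the variance by at least $\mathcal D(f)$ and does not increase the range. So, from an initial density bounded by a constant, polynomially many steps give total variation error $O(\sqrt\delta+e^{-N})$.

Choose each $\epsilon_e$ as a uniform multiple of $N^{-B-3}$ in $[0,1/N)$, plus exponentially small terms that make the subset sums distinct. By the isolation lemma (Mulmuley et al., 1987), with probability at least $1-N^{-B-1}$ the optimum beats every other labeling by $N^{-B-3}/2$. Theorem~\ref{t:main} then supplies an accurate sample from $\pi_t$ at $t=N^{B+5}$.

Decrease $t$ to $t_0$ in steps of at most $1/N$, and finally remove the tie-breaking terms. Run the chain after each change. Consecutive measures have bounded density ratios, and the errors add over polynomially many steps. A large $B'$ proves the theorem.
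\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:gap}]
For (a), take $q=1-e^{-1/a(\eta)}$ and apply Proposition~\ref{p:nec}(a).

For (b), Proposition~\ref{p:nec}(b) shows that the graph with $r$ copies of each edge is $ra_0$-thick. For large $r$, Theorem~\ref{t:risk} bounds the error by $e^{-rI\kappa_{ij}/2}+N^{-B}$. With one sign per edge, all signs on a minimum cut are coin tosses with probability $(1-\eta)^{\kappa_{ij}}$. So the one-sign minimax error is at least $\frac12(1-\eta)^{\kappa_{ij}}$. This exceeds $e^{-rI\kappa_{ij}/2}$ once $r$ is large in terms of $\eta$.
\end{proof}

\end{document}
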